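\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\trunc}{\operatorname{trunc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title{Near-optimal ground state approximation\\ for gapped two-dimensional Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The ground state of a gapped spin chain can be computed in polynomial time. For $n$ spins on a two-dimensional lattice, subexponential algorithms have required extra structure, such as frustration-freeness together with a gap for the subsystems.

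We remove these requirements. For every nearest-neighbor Hamiltonian on a square with a unique ground state and a constant spectral gap, we give a deterministic algorithm that approximates the ground state in $\exp(\sqrt n\,\log^{\cO(1)}n)$ arithmetic operations. The exponent matches, up to logarithmic factors, the lower bound implied by the randomized exponential time hypothesis.

The algorithm runs a truncated power iteration across length scales. Its analysis starts from recent entropy estimates for gapped ground states. At each scale, we turn these estimates into a short list of starting vectors and amplify their overlap with the target.
\end{abstract}

\section{Introduction}

Matrix product states are the standard way to compute ground states of gapped quantum spin chains. An area law for entanglement shows that accurate matrix product states exist \cite{Has07}, and polynomial-time algorithms find them \cite{LVV,Hua14a,ALVV}. On a square lattice with $n$ sites, a vertical cut crosses $\sqrt n$ edges. An area law therefore suggests a cost exponential in $\sqrt n$, while diagonalization has a cost exponential in $n$. This leads to a basic question of Hamiltonian complexity:
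\begin{quote}
\emph{Can the ground state of every gapped two-dimensional Hamiltonian be computed in subexponential time?}
\end{quote}

A small description does not come with a way to find it. Abrahamsen observed that the original one-dimensional algorithm would take doubly exponential time in two dimensions, even if an area law were known \cite{Abr}. He obtained the runtime $\exp(n^{1/2+o(1)})$ for frustration-free Hamiltonians whose subsystems are also gapped. Two recent preprints from OpenAI prove the area law and the existence of small tensor networks from the global gap alone \cite{OA1,OA2}. They do not give an algorithm.

Our starting point is the analysis of the truncated power method by Haj\l{}asz, Musco, Weare, and Webber \cite{HMWW}. They show that the damage from hard truncation is controlled by the compressibility of the \emph{target} eigenvector, however incompressible the iterates may be. A gap, a compressible target, and some initial overlap then give a cost that does not depend on the ambient dimension. In our problem the gap is assumed and compressibility is known, but no starting vector is given. We contribute the following.
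\begin{enumerate}
\item We show how to manufacture overlap. From candidates for the reduced states of small squares, we build vectors that overlap the reduced state of a larger region. We then recover that state without examining the distant parts of the lattice.
\item We alternate this construction with filtering and hard truncation over $\cO(\log\log n)$ length scales. The resulting algorithm answers the question above with the runtime $\exp(\sqrt n\,\log^{\cO(1)}n)$.
\end{enumerate}

We measure cost in arithmetic operations. We treat elementary functions and dense Hermitian eigendecompositions as exact, with cost polynomial in the matrix size, and we do not track rounding errors.

\subsection{Organization and notation}

Section~\ref{sec:main} contains preliminary observations, the main results, and related work. Sections~\ref{sec:trunc}--\ref{sec:multi} contain the proofs, and Section~\ref{sec:outlook} lists open problems.

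Let $\Lambda=\{1,\dots,L\}^2$ and $n=L^2$. Each site carries $\mathbb C^d$. The Hamiltonian $H=\sum_e h_e$ has one Hermitian term with $\|h_e\|\le1$ for each nearest-neighbor edge, so $\|H\|\le 2n$. We assume throughout that its ground energy $E_0$ and unit ground vector $\psi$ satisfy
\begin{equation}\label{eq:gap}
H-E_0I\succeq\Delta\,(I-\psi\psi^*),\qquad 0<\Delta\le 1 .
\end{equation}
All constants depend only on $d$ and $\Delta$. We assume that $n$ exceeds a large constant, since smaller systems can be diagonalized.

A region is a subset $U\subseteq\mathbb Z^2$, where sites outside $\Lambda$ carry a one-dimensional space. We write $U^{+w}$ for its sup-norm neighborhood of radius $w$, $\partial U$ for the edges of $\Lambda$ that leave it, and $H_U$ for the sum of the terms inside it. The reduced density matrix of a state $\phi$ on $U$ is $\phi_U$. Entropy, conditional mutual information, and relative entropy are written $S$, $I(\cdot:\cdot\mid\cdot)$, and $D(\cdot\|\cdot)$, with natural logarithms. Entropies of regions refer to $\psi$ unless a subscript names another state. We write $\|\cdot\|_1$ for the trace norm and $\|\cdot\|_F$, $\langle\cdot,\cdot\rangle$ for the Frobenius norm and inner product.

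The \emph{cells} at scale $r$ are the translates of $\{1,\dots,r\}^2$ by $r\mathbb Z^2$. The \emph{patch} of a cell is the $3\times3$ block of cells centered on it. A \emph{box} is a cell that meets $\Lambda$, or the patch of such a cell.

A matrix product state (MPS) has one tensor for each column of its region. The operation $\trunc_m$ sweeps through the cuts, keeps the $m$ largest singular values at each, and normalizes at the end. Sums, inner products, and truncations of MPS cost a polynomial in the number of columns, the dimension of a column, and the bond dimensions \cite{Ose}.

\section{Preliminary observations, main results, and related work}\label{sec:main}

\subsection{Preliminary observations on gapped ground states}

We import three estimates from the preprints \cite{OA1,OA2}. Nothing else from those papers is assumed.

\begin{theorem}[Known entropy estimates]\label{thm:known}
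Assumption \eqref{eq:gap} implies the following.
\begin{enumerate}
\item \textbf{Area law} \cite[Thm.~1.1]{OA1}. Every region satisfies $S(U)\le C|\partial U|$.
\item \textbf{Tail bound} \cite[Sec.~3.1]{OA1}. For $t\ge0$, the eigenvalues $\lambda$ of $\psi_U$ with $-\log\lambda>S(U)+t$ sum to at most $C\exp\bigl(-ct/\sqrt{1+|\partial U|}\bigr)$.
\item \textbf{Conditional information of a cell} \cite[Sec.~3.2]{OA2}. Let $x$ be a cell at scale $r$, and let $U$ be any union of other cells. If $U'$ is disjoint from $U$ and from the patch of $x$, then $I(x:U'\mid U)\le C(1+\log r)^C$.
\end{enumerate}
\end{theorem}

The first two estimates make $\psi$ compressible. If $U$ is a rectangle with sides at most $s$ and $\zeta\in(0,1/2)$, then the decreasingly ordered eigenvalues of $\psi_U$ satisfy
\begin{equation}\label{eq:compress}
\sum_{i>k}\lambda_i(\psi_U)\le\zeta
\qquad\text{whenever}\qquad
\log k\ge C\bigl(s+\sqrt s\,\log(1/\zeta)\bigr).
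\end{equation}
To use the third estimate, we fix $p=(\log n)^{C_0}$ with $C_0\ge2$ so large that
\begin{equation}\label{eq:markov}
I(x:U'\mid U)\le p\qquad\text{at every scale } r\le n .
\end{equation}

Given a good starting vector, compressibility already solves the problem. The next proposition, proved in Section~\ref{sec:trunc}, transfers the truncated power method from entries to singular values.

\begin{proposition}[Truncated power method]\label{prop:tpm}
Let $z_0$ be a unit vector with $|\psi^*z_0|^2\ge1/2$, and let $\eps\in(0,1/2)$. There are parameters
\[
m=\exp\bigl(\cO(\sqrt n+n^{1/4}\log(1/\eps))\bigr)
\quad\text{and}\quad
q=\cO(n\log(1/\eps))
\]
such that the iteration $z_t=\trunc_m\bigl((6nI-H)z_{t-1}\bigr)$ gives $|\psi^*z_q|^2\ge1-\eps$.
\end{proposition}

Finding $z_0$ is the hard part, and a standard reduction limits how fast it can be done. Take a 3-CNF formula with $N$ variables and $\cO(N)$ clauses. Assign a row to each variable and a column to each clause. Each site stores two bits: the value of its variable, and whether its clause is satisfied by the rows so far. Nearest-neighbor penalties enforce consistency and require every clause to be satisfied in the last row. A uniquely satisfiable formula gives a Hamiltonian with $d=4$, $\Delta=1$, and $n=\cO(N^2)$. By sparsification and isolation \cite{IPZ,CIKP}, an algorithm with runtime $\exp(o(\sqrt n))$ would refute the randomized exponential time hypothesis.

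\subsection{Main results for the multiscale method}

Our main theorem matches this exponent up to logarithmic factors.

\begin{theorem}[Ground states in two dimensions]\label{thm:main}
Fix $d$ and $\Delta$. For every Hamiltonian satisfying \eqref{eq:gap} and every $\eps\in(0,1/2)$, the deterministic Algorithm~\ref{alg:main} returns a unit MPS $\hat\psi$ with
\[
|\psi^*\hat\psi|^2\ge1-\eps
\qquad\text{and hence}\qquad
0\le\hat\psi^*H\hat\psi-E_0\le4n\eps .
\]
The number of arithmetic operations is at most
\[
\exp\bigl(\sqrt n\,(\log n)^{C}+Cn^{1/4}\log(1/\eps)\bigr).
\]
\end{theorem}

The theorem allows frustration and needs no gap for any subsystem. The second term in the exponent is negligible even for $\eps=\exp(-n^{1/4})$. To our knowledge, no runtime $\exp(o(n))$ was previously known under \eqref{eq:gap} alone, even for constant $\eps$.

The algorithm maintains guesses for the reduced states of boxes. Put $r_0=\lceil p^2\rceil$. By \eqref{eq:compress}, we can fix $\chi(r)=\lceil e^{C_1r}\rceil$ so that, for $r\ge r_0$, the eigenvalues of any rectangle with sides at most $3r$ beyond the first $\chi(r)$ sum to at most $n^{-9}$.

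A \emph{candidate} for a box $U$ at scale $r$ is a density matrix on $U$, stored as a purifying MPS of bond dimension at most $\chi(r)$. The purifying system is one extra tensor after the last column, so a candidate has rank at most $\chi(r)$. We say that we have \emph{valid lists of length $\ell$} at scale $r$ if every box $U$ has at most $\ell$ candidates, and one of them is within $n^{-3}$ of $\psi_U$ in trace norm. The algorithm does not know which one.

\begin{algorithm}[t]
\caption{Multiscale truncated power method}\label{alg:main}
\textbf{Input}: Hamiltonian $H$ satisfying \eqref{eq:gap}; accuracy $\eps$.\\
\textbf{Output}: MPS approximation to $\psi$.
\begin{algorithmic}[1]
\STATE $r\gets r_0$. Build valid lists at scale $r$ by Lemma~\ref{lem:base}.
\WHILE{$r<L$}
\STATE $M\gets\lceil\min\{r,L/r\}^{1/5}\rceil$
\STATE \emph{Filter}: enlarge the span of the candidates of each cell $x$ to a subspace $W_x$.
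\FOR{each patch at scale $Mr$ and each choice of old candidates along a frame around it}
\STATE \emph{Guide}: combine the chosen candidates into a starting vector for the frame.
\STATE \emph{Split}: extract a list of possible reduced states of the frame.
\STATE \emph{Fill}: extend each of them to the interior by minimizing the energy.
\STATE \emph{Truncate}: reduce each result to bond dimension $\chi(Mr)$ and add it to the new lists.
\ENDFOR
\STATE $r\gets Mr$
\ENDWHILE
\STATE $z_0\gets$ a leading eigenvector of the lowest-energy candidate for the cell containing $\Lambda$.
\STATE \textbf{Return} the vector $z_q$ from Proposition~\ref{prop:tpm}.
\end{algorithmic}
\end{algorithm}

The next theorem describes one pass through the loop. Its proof in Section~\ref{sec:multi} specifies the five steps.

\begin{theorem}[Changing scale]\label{thm:step}
Let $r_0\le r<L$, and let $M$ be an integer with $2\le M\le2r^{1/5}$. From valid lists of length $\ell$ at scale $r$, we can compute valid lists of length $\ell'$ at scale $Mr$, where
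\begin{equation}\label{eq:growth}
\log\ell'\le144M\,(\log\ell+3p).
\end{equation}
The cost is $\exp\bigl(\cO(M^2\log\ell+M^5p^2r)\bigr)$.
\end{theorem}

A new box contains order $M^2$ old cells, but the factor in \eqref{eq:growth} is linear in $M$. We guess candidates only along a thin frame, and the gap determines the interior. Thus $\log\ell$ grows like a perimeter.

\subsection{Related work}

The closest algorithm is Abrahamsen's \cite{Abr}. It uses the approximate ground-state projectors of Anshu, Arad, and Gosset \cite{AAG}, which require frustration-freeness and local gaps. It also handles degenerate ground spaces, which we do not. Kuwahara's counterexamples to R\'enyi area laws suggest that such projectors do not suffice for general gapped systems \cite{Kuw}. Without a gap, the two-dimensional problem remains QMA-complete under an area law \cite{Hua14b}. Tail estimates of the kind in Theorem~\ref{thm:known} go back to \cite{AHS}.

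Truncated power iterations were analyzed for sparse eigenvectors in \cite{YZ,HMWW} and for ground states of small $\ell^1$ norm in \cite{CWZ}. These guarantees assume a starting vector. In one dimension, \cite{LVV,ALVV} introduced subspaces that support the ground state, their improvement by filters, the trimming of bonds, and energy minimization under guessed boundary data. Our filter, fill, and truncate steps descend from those ideas.

The Gaussian filter and the decoupling argument of Lemma~\ref{lem:decouple} follow Hastings \cite{Has06,Has07}, and \cite{OA2} contains a similar decoupling step. Our starting vector is modeled on the Markov entropy decomposition \cite{PH}. Lemma~\ref{lem:split} is akin to correlation rounding \cite{BRS}, and Lemma~\ref{lem:base} is a search for heavy prefixes in the style of \cite{GL}.

\section{Analysis of truncation}\label{sec:trunc}

Both proofs in this section use the principle of \cite{HMWW} that only the target needs to be compressible.

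\begin{proof}[Proof of Proposition~\ref{prop:tpm}]
Put $\gamma=\Delta/(8n)$ and $\zeta=\gamma\eps/(16L)$. Use \eqref{eq:compress} to choose $k$ so that $\psi$ is within distance $\zeta$ of its rank-$k$ truncation at each vertical cut. Take $m=\lceil k/\zeta^2\rceil$, which has the stated size.

The eigenvalues of $6nI-H$ lie in $[4n,8n]$, and its relative gap is at least $\gamma$. A normalized multiplication therefore raises the squared overlap from $\alpha$ to at least
\[
\frac{\alpha}{\alpha+(1-\gamma)(1-\alpha)}\ge\alpha+\gamma\alpha(1-\alpha).
\]

Now truncate a vector of norm at most one at a single cut. The discarded part has Frobenius norm at most one and spectral norm at most $m^{-1/2}$. The rank-$k$ truncation of $\psi$ has trace norm at most $\sqrt k$. Hence the inner product with $\psi$ changes by at most $\sqrt{k/m}+\zeta\le2\zeta$. A full sweep lowers the squared overlap by at most $4L\zeta=\gamma\eps/4$, and the final normalization can only raise it.

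Thus $e_t=1-|\psi^*z_t|^2$ satisfies $e_{t+1}\le(1-\gamma/2)e_t+\gamma\eps/4$ whenever $e_t\le1/2$. This recursion preserves $e_t\le1/2$, and it gives $e_q\le\eps$ for $q=\lceil2\gamma^{-1}\log(1/\eps)\rceil$.
\end{proof}

\begin{lemma}[Truncating a guess]\label{lem:trunc}
Let $U$ be a box at scale $r\ge r_0$. Given a nonzero $\omega\succeq0$ on $U$, form a candidate by normalizing $\omega$, purifying it, and applying $\trunc_{\chi(r)}$. If $\|\omega-\psi_U\|_1\le n^{-9}$, then the candidate is within $n^{-3}$ of $\psi_U$.
\end{lemma}

\begin{proof}
The normalized state is within $2n^{-9}$ of $\psi_U$. To the left of each cut of the purification lies a rectangle with sides at most $3r$. By the choice of $\chi(r)$, the squared singular values beyond the first $\chi(r)$ sum to at most $3n^{-9}$. The squared error of a sweep is at most the sum of these tails over the cuts \cite[Thm.~2.2]{Ose}, which is at most $3Ln^{-9}$. The candidate is therefore within $\cO(n^{-4})$ of $\psi_U$.
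\end{proof}

\section{Analysis of local filters}\label{sec:filters}

We use three elementary inequalities. First, Fannes' inequality gives, for states on any region,
\begin{equation}\label{eq:fannes}
|S(\sigma)-S(\tau)|\le Cn\|\sigma-\tau\|_1^{1/2}.
\end{equation}
Second, Jensen's inequality gives, for a state $\sigma$ and a Hermitian matrix $K$,
\begin{equation}\label{eq:affinity}
\langle\sigma^{1/2},e^{-K/2}\rangle\ge\exp\Bigl(-\tfrac12\bigl(\tr\sigma K-S(\sigma)\bigr)\Bigr).
\end{equation}
In particular, $\langle\sigma^{1/2},\tau^{1/2}\rangle\ge e^{-D(\sigma\|\tau)/2}$; see \cite{CL}. Third, let $B$ be Hermitian, let $\mu,\mu'$ be real, and let $\|T\|_F,\|y\|_F\le1$. Evaluating $\langle T,By\rangle$ in two ways gives
\begin{equation}\label{eq:compare}
|\mu-\mu'|\,|\langle T,y\rangle|\le\|(B-\mu)T\|_F+\|(B-\mu')y\|_F .
\end{equation}

\subsection{Filtering and decoupling}

A filter turns every observable into one that has $\psi$ as an approximate eigenvector. It depends only on the nearby terms of $H$.

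\begin{lemma}[Local filter]\label{lem:filter}
There is a constant $\kappa\in(0,1)$ with the following property. For every region $U$ and integer $w\ge\log^2n$, there is a convex combination $\cF(O)=\sum_tg_tV_tOV_t^*$ of $e^{\cO(w)}$ unitary conjugations on $U^{+w}$ such that
\begin{equation}\label{eq:sharp}
\bigl\|\bigl(\cF(O)-\tr\psi_UO\bigr)\psi\bigr\|\le e^{-\kappa w}\|O\|
\qquad\text{for all $O$ supported on $U$.}
\end{equation}
If $U^{+w}$ lies in a square of side $s$, then each $V_t$ is a matrix product operator whose bond dimension and construction cost are $e^{\cO(sw^2)}$.
\end{lemma}

\begin{proof}
Put $H'=H_{U^{+w}}$. The Lieb--Robinson bound \cite{LR} gives a constant $v$ such that
\[
\|e^{itH}Oe^{-itH}-e^{itH'}Oe^{-itH'}\|\le Cn^2e^{v|t|-w}\|O\|.
\]
Let $g$ be the centered Gaussian density with variance $w/v^2$, and define
\[
\cG(O)=\int g(t)\,e^{itH'}Oe^{-itH'}\,dt .
\]
Replacing $H'$ by $H$ changes this integral by at most $2Cn^2e^{-w/2}\|O\|$. After the replacement, it maps $\psi$ to $\exp\bigl(-w(H-E_0)^2/(2v^2)\bigr)O\psi$. By \eqref{eq:gap}, this vector is within $e^{-w\Delta^2/(2v^2)}\|O\|$ of $(\tr\psi_UO)\psi$. Since $w\ge\log^2n$, the map $\cG$ satisfies \eqref{eq:sharp} for small $\kappa$.

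Next, restrict the integral to $|t|\le Cw$ and replace it by a normalized Riemann sum with $e^{\cO(w)}$ nodes. This costs an error of $e^{-w}\|O\|$. For each node, the block decomposition of Haah, Hastings, Kothari, and Low \cite{HHKL} approximates $e^{itH'}$ within $e^{-w}$ by a product $V_t$ of $\cO(w)$ layers. Each layer consists of forward or backward evolutions on disjoint strips of $\cO(w)$ columns. A strip has dimension $e^{\cO(sw)}$, which gives the bounds for $V_t$. Decreasing $\kappa$ absorbs the additional errors.
\end{proof}

\begin{lemma}[Decoupling]\label{lem:decouple}
Let $w\ge\log^2n$. Suppose that $U_1^{+w}$ and $U_2^{+w}$ are disjoint and nonadjacent, and that $I(U_1^{+w}:U_2^{+w})\le\kappa w$. Then
\[
\|\psi_{U_1\cup U_2}-\psi_{U_1}\otimes\psi_{U_2}\|_1\le2e^{-\kappa w/2}.
\]
\end{lemma}

\begin{proof}
Let $O$ be Hermitian on $U=U_1\cup U_2$ with $\|O\|\le1$, and let $\mu,\mu'$ be its expectations in the two states. Put $B=\cG(O)$. Let $T$ and $y$ be the square roots of $\psi_{U^{+w}}$ and $\psi_{U_1^{+w}}\otimes\psi_{U_2^{+w}}$.

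The preceding proof gives $\|(B-\mu)T\|_F\le e^{-\kappa w}$. Now apply that proof to two uncoupled copies of the lattice, with $U_1$ in the first copy and $U_2$ in the second. The doubled system has ground vector $\psi\otimes\psi$ and gap $\Delta$, and it produces the same operator $B$. Hence $\|(B-\mu')y\|_F\le e^{-\kappa w}$, with $\kappa$ chosen to cover both systems. Since \eqref{eq:affinity} gives $\langle T,y\rangle\ge e^{-\kappa w/2}$, the claim follows from \eqref{eq:compare}.
\end{proof}

\subsection{From small overlap to a short list}

A reduced state is not the leading eigenvector of any matrix that we know. However, by \eqref{eq:sharp}, it determines an approximate common eigenvector of all filtered observables. The next lemma shows that a small overlap with such a vector is enough to recover the state.

\begin{lemma}[Splitting]\label{lem:split}
Suppose we are given numbers $a,\delta\in(0,1)$, a positive linear map $\cB$ between matrix algebras with $\cB(I)\preceq I$, and a nonzero matrix $y_0$ with $\|y_0\|_F\le1$. In time polynomial in the dimensions and $1/(a\delta)$, we can list at most $C/(a\delta)^2$ positive-semidefinite matrices with the following property.

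Let $\rho$ be a density matrix. Suppose there is a matrix $T$ with $\|T\|_F=1$ and $|\langle T,y_0\rangle|\ge a$ such that
\begin{equation}\label{eq:joint}
\|(\cB(O)-\tr\rho O)\,T\|_F\le\theta\|O\|\quad\text{for all Hermitian }O,
\qquad\text{where }\theta\le c\,(a\delta)^7 .
\end{equation}
Then some listed matrix is within $\delta$ of $\rho$ in trace norm. Here $c$ and $C$ are absolute constants.
\end{lemma}

\begin{proof}
For a nonzero matrix $y$, define a mean and an unnormalized variance by
\[
m_y(O)=\frac{\langle y,\cB(O)y\rangle}{\|y\|_F^2},
\qquad
V_y(O)=\|(\cB(O)-m_y(O))\,y\|_F^2 .
\]
We split $y_0$ into pieces until every variance is small.

\paragraph{Step 1. Finding a large variance.}
The function $V_y$ is the quadratic form of a positive-semidefinite sesquilinear form on complex matrices. For any sesquilinear form on matrices, the derandomized algorithm of Naor, Regev, and Vidick \cite{NRV} finds in polynomial time two unitaries that attain a constant fraction of its maximum modulus over pairs of contractions. By Cauchy--Schwarz, one of the two attains this fraction for $V_y$. Passing to its real or imaginary part loses at most a factor of four. We thus obtain a Hermitian contraction $O_y$ with
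\[
V_y(O_y)\ge c_0\max_{O=O^*,\ \|O\|\le1}V_y(O),
\]
where $c_0\in(0,1)$ is absolute.

\paragraph{Step 2. Building the tree.}
Put $v=c_0(a\delta/4)^2$ and start from the root $y_0$. If $V_y(O_y)<v$, then $y$ is a leaf, and we list the matrix $\omega_y\succeq0$ defined by $\tr\omega_yO=m_y(O)$.

Otherwise, let $\nu$ be the spectral measure of $B=\cB(O_y)$ in the vector $y$. It has mass $\|y\|_F^2\le1$, support in $[-1,1]$, and mean $m=m_y(O_y)$. From $\int(b-m)^2\,d\nu\ge v$ and $|b-m|\le2$, we get
\[
\int(b-m)_+\,d\nu=\int(m-b)_+\,d\nu\ge v/4 .
\]
It follows that $\nu\{b<m\}\ge v/8$ and $\nu\{b>m+v/8\}\ge v/16$.

Divide $[m,m+v/8)$ into $\lceil16/a^2\rceil$ intervals of equal length $2g$. The lightest interval has mass at most $a^2/16$. Let $b_0$ be its midpoint. The children of $y$ are its spectral components with $B\le b_0$ and with $B>b_0$.

The squared norms of the children sum to $\|y\|_F^2$, and each is at least $v/16$. Therefore the tree has at most $16/v$ leaves and depth at most $16/v$.

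\paragraph{Step 3. Following the target.}
We have $g\ge a^2v/272$. For small $c$, the assumption on $\theta$ then gives
\begin{equation}\label{eq:budget}
\frac{16}{v}\cdot\frac{2\theta}{g}\le\frac a8 .
\end{equation}
Consider an internal node with $|\langle T,y\rangle|\ge a/2$, and put $\mu=\tr\rho O_y$. By \eqref{eq:joint}, the spectral component of $T$ at distance at least $g/2$ from $\mu$ has norm at most $2\theta/g$.

If $|\mu-b_0|<g/2$, the rest of $T$ lies in the lightest interval. This would give $|\langle T,y\rangle|\le a/4+2\theta/g<a/2$, a contradiction. Hence $|\mu-b_0|\ge g/2$, and the child $y'$ on the same side as $\mu$ satisfies
\[
|\langle T,y'\rangle|\ge|\langle T,y\rangle|-2\theta/g .
\]
By \eqref{eq:budget}, we can follow these children from the root to a leaf $y$ with $|\langle T,y\rangle|\ge a/2$. At this leaf, every Hermitian contraction has $V_y(O)\le(a\delta/4)^2$. Inequality \eqref{eq:compare} gives
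\[
|\tr(\omega_y-\rho)O|\le\frac2a\Bigl(\theta+\frac{a\delta}4\Bigr)\le\delta .
\]
Maximizing over $O$ proves the lemma.
\end{proof}

\subsection{The smallest scale}

At the first scale we have no useful overlap. In exchange, the boxes are so small that we can measure a complete set of filtered observables.

\begin{lemma}[Initial lists]\label{lem:base}
We can compute valid lists of length $e^{\cO(r_0^4)}$ at scale $r_0$ in $e^{\cO(r_0^4)}$ operations.
\end{lemma}

\begin{proof}
Fix a box $U$ and a Frobenius-orthonormal basis $O_1,\dots,O_m$ of its Hermitian operators, so $m=e^{\cO(r_0^2)}$. Put $\mu_i=\tr\psi_UO_i$ and $h=n^{-10}/m$. Apply Lemma~\ref{lem:filter} with $w=\cO(r_0^2)$ so large that $e^{-\kappa w}\le h/(40m^2)$. The space of $U^{+w}$ has dimension $N=e^{\cO(r_0^4)}$.

For each $j=0,\dots,m$, cut the real line into bins at the points of $h(\mathbb Z+j/(m+1))$. A string of $t$ bins determines spectral projectors $\Pi_1,\dots,\Pi_t$ of $\cF(O_1),\dots,\cF(O_t)$. Give the string the weight $\|\Pi_t\cdots\Pi_1\|_F^2$. The weights of all strings of length $t$ sum to $N$.

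Starting from the empty string, extend the retained strings by one bin in all ways and keep the $2N$ heaviest. After $m$ rounds, each retained string has bin midpoints $\hat\mu_i$. We apply Lemma~\ref{lem:trunc} to the positive part of $\sum_i\hat\mu_iO_i$, when it is nonzero.

Each $\mu_i$ is closer than $h/(2m+2)$ to at most one of the $m+1$ grids. So some grid has distance at least $h/(4m)$ from every $\mu_i$. For this grid, take the bins that contain $\mu_1,\dots,\mu_m$. By \eqref{eq:sharp},
\[
\|(I-\Pi_i)\psi\|\le\frac{4m}{h}\,e^{-\kappa w}\le\frac1{10m},
\qquad\text{so}\qquad
\|\Pi_t\cdots\Pi_1\psi\|\ge\frac9{10}.
\]
Every prefix of this string has weight above $1/2$, so it is never discarded. Its matrix $\sum_i\hat\mu_iO_i$ is within $mh=n^{-10}$ of $\psi_U$ in trace norm. Taking the positive part at most doubles this error, and Lemma~\ref{lem:trunc} applies.
\end{proof}

\section{Analysis of the multiscale method}\label{sec:multi}

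The proof of Theorem~\ref{thm:step} balances two exponents. Assembling a frame from local candidates leaves an overlap of only $e^{-\cO(Mp)}$. A filter of width $w$ has error $e^{-\kappa w}$. A width of order $M^2p$ makes this error far smaller than the overlap, and the filter is still affordable.

\begin{proof}[Proof of Theorem~\ref{thm:step}]
Set
\[
w=\lceil2000M^2p/\kappa\rceil,\qquad
\theta=e^{-\kappa w/2},\qquad
a=e^{-144Mp},\qquad
\delta=n^{-20}.
\]
Since $M\le2r^{1/5}$ and $p\le\sqrt r$, we have $\log^2n\le w\le r$. Also $\theta\le c(a\delta)^7$, as Lemma~\ref{lem:split} requires. In this proof, ``cell'' means a cell at scale $r$.

\paragraph{Step 1. Filter.}
For a cell $x$ that meets $\Lambda$, let $P_x$ project onto the sum of the supports of its candidates. Its rank is at most $\ell\chi(r)$, and validity gives $\tr\psi_xP_x\ge1/2$. Take the unitaries $V_t$ from Lemma~\ref{lem:filter} for the region $x$. Let $W_x$ be the span of the vectors
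\[
(I\otimes f^*)\,V_t\,(u\otimes f'),
\]
where $u$ lies in the range of $P_x$ and $f,f'$ are basis configurations of the rim $x^{+w}\setminus x$. The rim has $\cO(rw)$ sites, so
\begin{equation}\label{eq:dim}
\log\dim W_x\le\log\ell+\cO(rw).
\end{equation}

Let $\Pi_x$ project onto $W_x$. By construction, $\Pi_x$ fixes $\cF(P_x)\psi$. Hence \eqref{eq:sharp} gives $\|(I-\Pi_x)\psi\|\le2e^{-\kappa w}$. This is the power step, which restores the accuracy lost in the previous truncation.

For a union $U$ of cells, let $W_U$ and $\Pi_U$ be the corresponding tensor products. The unit vector $\phi=\Pi_{\mathbb Z^2}\psi/\|\Pi_{\mathbb Z^2}\psi\|$ satisfies
\begin{equation}\label{eq:phi}
\|\phi-\psi\|\le4\sqrt n\,e^{-\kappa w}\le\theta/5 .
\end{equation}
It appears only in the analysis.

Now fix a patch $Q_0$ at scale $Mr$, and put $Q_i=Q_0^{+ir}$. Define a frame and its middle part by
\[
Y=Q_6\setminus Q_0,\qquad Z=Q_5\setminus Q_1 .
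\]
Then $Z^{+w}\subseteq Y$. Let $x_1,\dots,x_k$ be the cells of $Y$ that meet $\Lambda$, so
\[
k\le(3M+12)^2-(3M)^2\le144M .
\]
We run Steps 2--5 for each of the at most $\ell^k$ ways to choose one candidate for the patch of every $x_i$. Any run that must normalize a zero matrix is dropped. It suffices to analyze the choice in which all $k$ candidates are accurate to $n^{-3}$.

\paragraph{Step 2. Guide.}
Divide $x_1\cup\dots\cup x_{i-1}$ into the part $U_i$ inside the patch of $x_i$ and the remaining part $U_i'$. Project the $i$th chosen candidate onto the subspaces $W_x$, normalize it, and call its reduced state on $x_i\cup U_i$ by the name $\omega_i$. By \eqref{eq:phi},
\[
\|\omega_i-\phi_{x_i\cup U_i}\|_1=\cO(n^{-3}).
\]
Let $\tau_i$ be the average of $\omega_i$ and the maximally mixed state on $W_{x_i\cup U_i}$. Let $\tau_i'$ be the reduced state of $\tau_i$ on $U_i$. Since $\tau_i\succeq\omega_i/2$ and $\|\log\tau_i\|=\cO(n)$, inequality \eqref{eq:fannes} gives
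\begin{equation}\label{eq:local}
D(\phi_{x_i\cup U_i}\|\tau_i)\le D(\omega_i\|\tau_i)+o(1)\le\log2+o(1)\le1 .
\end{equation}
On the space $W_Y$, define
\[
K=\sum_{i=1}^k(\log\tau_i'-\log\tau_i),\qquad y_0=e^{-K/2}.
\]
For every state $\sigma$ on $W_Y$, the chain rule for entropy gives
\begin{equation}\label{eq:free}
\tr\sigma K-S(\sigma)=\sum_{i=1}^k\Bigl[I_\sigma(x_i:U_i'\mid U_i)+D(\sigma_{x_i\cup U_i}\|\tau_i)-D(\sigma_{U_i}\|\tau_i')\Bigr].
\end{equation}
Each bracket is nonnegative, by strong subadditivity and monotonicity of relative entropy. Taking $\sigma$ proportional to $e^{-K}$ shows that $\|y_0\|_F^2=\tr e^{-K}\le1$.

Next take $\sigma=\phi_Y$. By \eqref{eq:markov}, \eqref{eq:fannes}, \eqref{eq:phi}, and \eqref{eq:local}, each bracket is at most $p+2\le2p$. Thus \eqref{eq:affinity} gives the initial overlap
\begin{equation}\label{eq:overlap}
\langle\phi_Y^{1/2},y_0\rangle\ge e^{-kp}\ge a .
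\end{equation}

\paragraph{Step 3. Split.}
Let $\cF$ now be the filter for $Z$. For an operator $O$ on $W_Z$, extended by zero, define the operator $\cB(O)=\Pi_Y\cF(O)\Pi_Y$ on $W_Y$. The map $\cB$ is positive, and $\cB(I)\preceq I$. By \eqref{eq:sharp} and \eqref{eq:phi},
\[
\bigl\|(\cB(O)-\tr\phi_ZO)\,\phi_Y^{1/2}\bigr\|_F
=\bigl\|\Pi_Y(\cF(O)-\tr\phi_ZO)\phi\bigr\|
\le\bigl(e^{-\kappa w}+4\|\phi-\psi\|\bigr)\|O\|
\le\theta\|O\| .
\]
Together with \eqref{eq:overlap}, this verifies the hypotheses of Lemma~\ref{lem:split} for $\rho=\phi_Z$ and $T=\phi_Y^{1/2}$. We obtain at most $C/(a\delta)^2\le e^{432Mp}$ matrices, one of which satisfies
\begin{equation}\label{eq:frame}
\|\omega-\phi_Z\|_1\le\delta .
\end{equation}

\paragraph{Step 4. Fill.}
Consider quantum channels $\cR$ from $W_{Q_4\setminus Q_1}$ to $W_{Q_4}$, extended by the identity outside $Q_4$. For each listed $\omega$, find a channel that minimizes
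\[
\tr\bigl(H_{Q_5}\,\cR(\omega)\bigr)
\]
up to an additive error $\delta$. This is a semidefinite program in the Choi matrix of $\cR$. We claim that \eqref{eq:frame} implies
\begin{equation}\label{eq:filled}
\|\cR(\omega)-\psi_{Q_5}\|_1\le n^{-9}.
\end{equation}

First we exhibit a channel with low energy. Apply the chain rule over the cells of $Q_2$, whose patches all lie in $Q_3$. By \eqref{eq:markov},
\[
I(Q_2:Q_3^c)\le(3M+4)^2p\le\kappa w .
\]
Since $w\le r$, Lemma~\ref{lem:decouple} applies to $Q_1$ and $Q_4^c$. With \eqref{eq:fannes} and \eqref{eq:phi}, it gives $I_\phi(Q_1:Q_4^c)=\cO(n\sqrt\theta)\le\delta^2$. Because $\phi$ is pure,
\[
I_\phi(Q_1:Q_5\setminus Q_4\mid Q_4\setminus Q_1)
\le I_\phi(Q_1:Q_4^c\mid Q_4\setminus Q_1)
=I_\phi(Q_1:Q_4^c)\le\delta^2 .
\]
The Fawzi--Renner theorem \cite{FR} states that for every state $\sigma_{ABC}$, some channel from $B$ to $AB$ maps $\sigma_{BC}$ to within $2\sqrt{I_\sigma(A:C\mid B)}$ of $\sigma_{ABC}$ in trace norm. Hence some feasible channel $\cR_0$ has $\|\cR_0(\phi_Z)-\phi_{Q_5}\|_1\le2\delta$. Channels do not increase the trace norm. Using \eqref{eq:frame} twice, the computed channel therefore satisfies
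\[
\tr\bigl(H_{Q_5}\cR(\phi_Z)\bigr)\le\tr\bigl(H_{Q_5}\phi_{Q_5}\bigr)+\cO(n\delta).
\]

Now we use the gap. The matrix $\xi=\cR(\phi_{Q_1^c})$ is a state of the whole lattice. It equals $\cR(\phi_Z)$ on $Q_5$, and it agrees with $\phi$ on $Q_4^c$. Every term of $H$ lies in $Q_5$ or in $Q_4^c$. Hence
\[
\tr H\xi\le\phi^*H\phi+\cO(n\delta)\le E_0+\cO(n\delta).
\]
By \eqref{eq:gap}, we have $\psi^*\xi\psi\ge1-\cO(n\delta)$, so $\|\xi-\psi\psi^*\|_1=\cO(\sqrt{n\delta})=\cO(n^{-19/2})$. Since $\|\cR(\omega)-\xi_{Q_5}\|_1\le\delta$, this proves \eqref{eq:filled}.

\paragraph{Step 5. Truncate.}
Reduce each $\cR(\omega)$ to the patch $Q_0$ and to its central square of side $Mr$. Apply Lemma~\ref{lem:trunc} to both reduced states at scale $Mr$. Truncation may destroy the inaccurate guesses, which does no harm. By \eqref{eq:filled}, the new lists are valid. Their length is at most $\ell^{144M}e^{432Mp}$, which proves \eqref{eq:growth}.

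\paragraph{Step 6. Operation count.}
By Lemma~\ref{lem:filter}, the space $W_x$ is spanned by $\ell e^{\cO(rw)}$ explicit MPS of bond dimension $e^{\cO(rw^2)}$. Their Gram matrix yields an orthonormal basis of bond dimension $\ell e^{\cO(rw^2)}$.

A vertical cut of $Q_6$ meets $\cO(M)$ cells. So the product basis vectors, and the unitaries in the filter for $Z$, have bond dimension $\exp(\cO(M\log\ell+Mrw^2))$. Contracting these networks column by column gives the matrix of $\cB$ and the restriction of $H_{Q_5}$ to $W_{Q_5}$. The purifications in Step 5 are explicit sums over the product basis.

All other operations are polynomial in $1/(a\delta)$ and $\dim W_{Q_6}$. By \eqref{eq:dim}, this dimension is $\exp(\cO(M^2\log\ell+M^2rw))$. There are at most $n\ell^{144M}$ runs. Substituting $w=\cO(M^2p)$ gives the stated cost.
\end{proof}

It remains to check the schedule of scales. Each pass loses a constant factor in \eqref{eq:growth}, so we need few passes. Each pass also has an overhead $M^5$, so $M$ must shrink as $r$ approaches $L$.

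\begin{proof}[Proof of Theorem~\ref{thm:main}]
While $r_0\le r<L$, the choice of $M$ in Algorithm~\ref{alg:main} satisfies
\[
2\le M\le2r^{1/5},\qquad M^5r\le32L,\qquad Mr\le2L .
\]
By Lemma~\ref{lem:base} and Theorem~\ref{thm:step}, the lists are valid at every scale.

While $r\le\sqrt L$, each pass multiplies $\log r$ by at least $6/5$. Afterward, each pass multiplies $\log(L/r)$ by at most $4/5$. Once $r\ge L/2$, one more pass suffices. Thus the number of passes is $J=\cO(\log\log n)$.

Let $u=(\log\ell)/r$. Initially $u=\cO(r_0^3)$, and \eqref{eq:growth} replaces $u$ by at most $144(u+1)$. Hence $u=\cO(144^Jr_0^3)=\log^{\cO(1)}n$ throughout. Each pass therefore costs
\[
\exp\bigl(\cO(M^2ru+M^5rp^2)\bigr)=\exp\bigl(L\log^{\cO(1)}n\bigr).
\]

At the last scale, one cell contains $\Lambda$, and one of its candidates is within $n^{-3}$ of $\psi\psi^*$. The lowest-energy candidate $\omega$ has energy at most $E_0+2n^{-2}$, so \eqref{eq:gap} gives $\psi^*\omega\psi\ge1-\cO(n^{-2})$. Its leading eigenvector $z_0$ then satisfies $|\psi^*z_0|^2\ge1/2$.

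We read off $z_0$ from the singular value decomposition at the last cut of the purification. It is an MPS of bond dimension $e^{\cO(L)}$. The Hamiltonian is a matrix product operator of bond dimension $\cO(L)$, so each iteration in Proposition~\ref{prop:tpm} costs a polynomial in $m$ and $e^{L}$. That proposition gives the claimed overlap and runtime. The energy bound follows from $\|H-E_0I\|\le4n$.
\end{proof}

\section{Conclusions and outlook}\label{sec:outlook}

We showed that a global spectral gap is enough to compute a two-dimensional ground state in $\exp(\sqrt n\,\log^{\cO(1)}n)$ operations. The three quantities that govern truncated iterations in \cite{HMWW} each have a role. The gap supplies the filter and determines the interior of a frame. Compressibility allows every guess to be truncated. The overlap, which is usually assumed, is produced here from approximate conditional independence at the previous scale.

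The result concerns asymptotic complexity. Its logarithmic factors are large, and we have not implemented the method or analyzed it in finite precision. It remains open whether the runtime can be lowered to $\exp(\cO(\sqrt n))$, whether degenerate ground spaces can be treated, and whether an analogous result holds in three dimensions.

\end{document}
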